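\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\trc}{trc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gl}{gl}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bs}{\backslash}
\newcommand{\un}{\underline}
\newcommand{\td}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
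\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{eg}[equation]{Example}
\newtheorem{construction}[equation]{Construction}

\title[Telescopic Euler characteristics]
{Telescopic Euler characteristics\\ of orbispaces and infinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A discrete group $G$ with a finite model for $\un{E}G$ has an Euler characteristic in $\pi_0$ of the $T(2)$-local sphere. For $p\geq 5$, its image in the $K(2)$-local sphere is the integer computed by Hopkins--Kuhn--Ravenel and L\"uck--Patchkoria--Schwede. We show that the telescopic Euler characteristic is in general not an integer. We compute its image in a twisted form of $\TR$ by a character formula in which commuting pairs are replaced by pairs satisfying a Baumslag--Solitar relation. Symmetric groups yield infinitely many independent elements in the kernel of $\pi_0\mS_{T(2)}\to\pi_0\mS_{K(2)}$. For integral symplectic groups, the leading term of the formula vanishes precisely at the irregular primes.
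\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper asks whether the Euler characteristic formulas of chromatic character theory remain true when Morava $K$-theory is replaced by a telescope. At height two and primes $p\geq 5$ we show that they fail, already for symmetric groups. We measure the failure by a new character formula, whose terms are indexed by homomorphisms out of non-abelian groups.

We start with the background. For a group $G$, let $G_{n,p}$ be the set of commuting $n$-tuples of elements of $p$-power order. Hopkins, Kuhn and Ravenel \cite[Theorem B]{HKR} proved that $\chi_{K(n)}(BG)=|G\bs G_{n,p}|$ when $G$ is finite. L\"uck, Patchkoria and Schwede \cite[Theorem A]{LPS} extended this to discrete groups with a finite model for the classifying space of proper actions $\un{E}G$:
\[ \chi_{K(n)}(BG)\ =\sum_{[g_1,\dots,g_n]\in G\bs G_{n,p}}\chi_\mQ(BC\td{g_1,\dots,g_n}). \]
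They use this formula to relate chromatic invariants of arithmetic groups to class numbers and zeta values.

These integers have a homotopical refinement. Let $T(n)$ be the telescope of a $v_n$-self map. By Kuhn's Tate vanishing theorem \cite{Kuhn}, the $T(n)$-localization of $\Sigma^\infty_+BG$ is dualizable for every such group. The trace of its identity is the \emph{telescopic Euler characteristic}
\[ \chi_{T(n)}(BG)\ \in\ \pi_0\mS_{T(n)}, \]
where $\mS_{T(n)}$ is the $T(n)$-local sphere. For $n=2$ and $p\geq5$ its image in $\pi_0\mS_{K(2)}$ is the integer $\chi_{K(2)}(BG)$. So Ravenel's telescope conjecture would have forced $\chi_{T(2)}(BG)$ to equal this integer. Burklund, Hahn, Levy and Schlank \cite{BHLS} disproved the conjecture by exhibiting $T(n)$-local algebraic $K$-theory spectra that are not $K(n)$-local. It is natural to ask which classical calculations actually change.
\smallskip

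{\bf Our results.}
Throughout the paper $p\geq 5$ is a prime. For $k\geq 0$ we set $u_k=(1+p)^{p^k}$ and consider the pro-$p$ group
\[ \Gamma_k\ =\ \td{x,y\mid yxy^{-1}=x^{u_k}}\ \cong\ \mZ_p\rtimes\mZ_p . \]
A continuous homomorphism $\rho$ from $\Gamma_k$ to a discrete group $G$ is a pair of elements of $p$-power order that satisfy this relation. We write $C(\rho)$ for the centralizer of its image. If $G$ has a finite model for $\un{E}G$, we define
\[ \chi_k(G)\ =\sum_{[\rho]\in G\bs\Hom(\Gamma_k,G)}\chi_\mQ(BC(\rho)). \]
For large $k$ the two elements are forced to commute, and $\chi_k(G)=\chi_{K(2)}(BG)$. The main result, proved as Theorem \ref{thm:formula}, says that the telescope also sees the small values of $k$.
\smallskip

{\bf Theorem A.} {\em
There are an $\mF_p$-vector space $U$, linearly independent elements $\epsilon_0,\epsilon_1,\epsilon_2,\dots$ of $U$, and a homomorphism $\tau\colon\pi_0\mS_{T(2)}\to U$ with $\tau(1)=\epsilon_0$, with the following property. For every discrete group $G$ with a finite model for $\un{E}G$,
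\[ \tau\big(\chi_{T(2)}(BG)\big)\ =\ \chi_0(G)\cdot\epsilon_0\ +\ \sum_{i\geq 1}\frac{\chi_i(G)-\chi_{i-1}(G)}{p^i}\cdot\epsilon_i . \]
The coefficients are integers, and almost all of them are zero.
}\smallskip

For finite groups the coefficients have a simple meaning. The set $G\bs G_{2,p}$ is permuted by $[g,h]\mapsto[g^{1+p},h]$, and the coefficient of $\epsilon_i$ is the number of cycles of length $p^i$. Thus Morava $K$-theory counts the Hopkins--Kuhn--Ravenel set, while the telescope remembers, modulo $p$, the cycle type of a permutation of it.

The space $U$ comes from topological restriction homology. Let $\ell$ be the $p$-complete connective Adams summand, with the Adams operation $\psi=\psi^{1+p}$. Let $\TR(\ell,\psi)$ be the $p$-typical $\TR$ of $\ell$ with coefficients in the bimodule twisted by $\psi$. Its $\pi_0$ is the ring $W$ of $p$-typical Witt vectors of $\mZ_p$. We take $U=T(2)_0\TR(\ell,\psi)$, where $T(2)=v_2^{-1}V(1)$, and $\epsilon_i$ is the $i$-fold Verschiebung of $1$. The technical core of the paper is the following calculation, see Theorem \ref{thm:kernel}.
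\smallskip

{\bf Theorem B.} {\em
The kernel of $W/p\to T(2)_0\TR(\ell,\psi)$ is one-dimensional. It is spanned by an infinite sum $\sum_{i\geq1}c_i\epsilon_i$ in which every $c_i$ is non-zero.
}\smallskip

{\bf Computations and applications.}
The next result is proved in Examples \ref{eg:symmetric} and \ref{eg:symplectic}.
\smallskip

{\bf Theorem C.} {\em
For $j\geq 2$, let $G_j$ be the symmetric group $\Sigma_{p^j}$. Then the elements
\[ \chi_{T(2)}(BG_j)-\chi_{K(2)}(BG_j) \]
lie in the kernel of $\pi_0\mS_{T(2)}\to\pi_0\mS_{K(2)}$, and their images in $\pi_0T(2)$ are linearly independent. The same holds for $G_j=Sp_{p^{j-1}(p-1)}(\mZ)$ if $p$ is a regular prime. Moreover, $\tau(\chi_{T(2)}(BSp_{p(p-1)}(\mZ)))$ is a multiple of $\epsilon_0$ if and only if $p$ is irregular.
}\smallskip

For instance, at $p=5$ the element $\chi_{T(2)}(B\Sigma_{25})-493$ is non-zero in $\pi_0\mS_{T(2)}$ and zero in $\pi_0\mS_{K(2)}$. Our proofs do not use the failure of the telescope conjecture as an input.

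The results stop short of a full telescopic character theory. They concern height two and $p\geq5$, and they detect classes modulo $(p,v_1)$ only. We do not determine the additive orders of the classes in Theorem C. Nor do we decide whether the rational character isomorphism of \cite{HKR} has a $T(n)$-local version.
\smallskip

{\bf Organization.}
Section \ref{sec:euler} introduces the invariants, in the generality of compact orbispaces. Section \ref{sec:K} moves them to algebraic $K$-theory. Section \ref{sec:TR} shows that $V(2)_*\TR(\ell,\psi)$ vanishes in high degrees. This reduces Theorem B to a calculation in one degree, which is carried out in Section \ref{sec:torsion}. Section \ref{sec:formula} proves the character formula, and Section \ref{sec:examples} contains the examples.
\smallskip

{\bf Related work.}
The closest earlier work is \cite{BHLS}. The idea of detecting telescopic phenomena in the $K$-theory and Hochschild homology of $\ell^{h\mZ}$ comes from there. That paper also proves boundedness results close to our Proposition \ref{prop:bounded}, and for $p\geq7$ it computes $T(2)_*K(R)$ for certain finite Galois extensions $R$ of the $K(1)$-local sphere. Deducing boundedness from the Segal conjecture and the vanishing of the canonical map is the method of Hahn and Wilson \cite{HW}. The description of cardinalities as $K$-theory classes is due to Ben-Moshe, Carmeli, Schlank and Yanovski \cite{BCSY}.

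Burklund, Carmeli, Hahn, Levy, Schlank and Yanovski have announced applications of \cite{BHLS} to the size of telescopic homotopy groups. As we recall that announcement, it includes the independence of the semiadditive cardinalities of cyclic $p$-groups at height two, for $p\geq 7$. We know of no written account. That statement is recovered in Example \ref{eg:cyclic}, and the credit for it should go to them. It does not by itself give Theorem C, since the Euler characteristic of a non-trivial cyclic $p$-group is divisible by $p$. To our knowledge, the formula for general groups, the consequences for Euler characteristics, the exact kernel in Theorem B and the case $p=5$ are new.

Heuts and Patchkoria \cite{HP} study duality and $E$-theoretic orbifold Euler characteristics for the groups considered here. Ragimov \cite{Ragimov} constructs universal transchromatic characters, which apply in particular to $T(n)$-local objects.

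\section{Telescopic Euler characteristics}\label{sec:euler}

In this section we define the two sides of the character formula and record the formal properties that reduce it to finite $p$-groups.

We write $q=p^2$. The Smith--Toda complex $V(1)$ is a homotopy associative and commutative ring spectrum. It carries a class $v=v_2$ of degree $2q-2$, see \cite[Section 1]{AR}. We let $V(2)$ be the cofiber and $T(2)$ the telescope of multiplication by $v$. For every spectrum $Y$ there is an exact sequence
\begin{equation}\label{eq:les}
 V(1)_{j-2q+2}Y\xrightarrow{\ v\ }V(1)_jY\longrightarrow V(2)_jY\xrightarrow{\ \partial\ }V(1)_{j-2q+1}Y\xrightarrow{\ v\ }V(1)_{j-1}Y,
\end{equation}
and $V(1)_*L_{T(2)}Y=T(2)_*Y$. We identify discrete rings with their Eilenberg--Mac\,Lane spectra.

\begin{construction}[Cardinalities]
Let $G$ be a finite group. By \cite{Kuhn}, the norm from homotopy orbits to homotopy fixed points is an equivalence in $T(2)$-local spectra. So for a $T(2)$-local spectrum $Y$ with trivial action, the inverse of the norm followed by the fold map is a natural map $\int_{BG}\colon Y^{hG}\to Y$. The \emph{cardinality} of $BG$ is
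\[ |BG|\ =\ \textstyle\int_{BG}1\ \in\ \pi_0\mS_{T(2)}. \]
We use two facts from \cite[Section 3]{CSY}. First, $\int_{BG}$ takes the transfer of $1$ from a subgroup $H$ to $|BH|$. Second, $L_{T(2)}\Sigma^\infty_+BG$ is dualizable, and the trace of its identity is the cardinality of the free loop space:
\begin{equation}\label{eq:dim}
 \chi_{T(2)}(BG)\ =\ \sum_{[h]\in G\bs G}|BC\td{h}| .
\end{equation}
The sum runs over all conjugacy classes of $G$.
\end{construction}

We follow \cite[Section 1]{LPS} for orbispaces. An orbispace $X$ has a value $X(K)$ at every finite group $K$, and $X(1)$ is its underlying space. The global classifying space of a discrete group $G$ satisfies $(B_{\gl}G)(K)\simeq\coprod_{[\alpha]}BC(\alpha)$, where $\alpha$ runs over the conjugacy classes of monomorphisms $K\to G$. Compact orbispaces are built from the $B_{\gl}G$ with $G$ finite by finitely many homotopy pushouts. If $G$ has a finite model for $\un{E}G$, then $B_{\gl}G$ is compact.

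For compact $X$, the spectrum $L_{T(2)}\Sigma^\infty_+X(1)$ is therefore dualizable. We write $\chi_{T(2)}(X(1))$ for the trace of its identity. It is additive in homotopy pushouts by \cite{May}.

\begin{defn}
For a compact orbispace $X$ and $k\geq0$, we set
\[ \chi_k(X)\ =\ \sum_N\chi_\mQ\big(X(\Gamma_k/N)\big), \]
where $N$ runs over the open normal subgroups of $\Gamma_k$.
\end{defn}

The sum is finite because $X(K)$ is empty when $K$ has large order, and $\chi_k$ is additive in homotopy pushouts. Sorting homomorphisms by their kernels shows that $\chi_k(B_{\gl}G)$ is the number $\chi_k(G)$ of the introduction. Since $u_k\equiv1$ modulo $p^{k+1}$, the groups $\Gamma_k$ and $\mZ_p^2$ have the same quotients of order at most $p^{k+1}$. So \cite[Section 2]{LPS} gives $\chi_k(X)=\chi_{K(2)}(X(1))$ for large $k$.

\begin{lemma}\label{lem:K2}
For every compact orbispace $X$, the image of $\chi_{T(2)}(X(1))$ in $\pi_0\mS_{K(2)}$ is the integer $\chi_{K(2)}(X(1))$.
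\end{lemma}
\begin{proof}
Let $E$ be Morava $E$-theory of height two. Base change preserves traces. So the image in $\pi_0E$ is the trace of the identity of the perfect $E$-module $L_{K(2)}(E\otimes X(1)_+)$, and this is $\chi_{K(2)}(X(1))$. The descent spectral sequence for $\mS_{K(2)}\to E$ is concentrated in filtrations at most $4$ and in internal degrees divisible by $2p-2\geq8$. Hence $\pi_0\mS_{K(2)}\to\pi_0E$ is injective.
\end{proof}

\begin{lemma}\label{lem:sylow}
For every finite group $G$ there are numbers $e_P\in\mZ_{(p)}$, indexed by $p$-subgroups $P$ of $G$, such that for all $k\geq0$,
\[ |BG|=\sum_Pe_P\,|BP|\qquad\text{and}\qquad
   \frac{|\Hom(\Gamma_k,G)|}{|G|}=\sum_Pe_P\,\frac{|\Hom(\Gamma_k,P)|}{|P|}. \]
\end{lemma}
\begin{proof}
By \cite{Dress}, the $p$-local Burnside ring of $G$ contains an idempotent $e$ whose marks are $1$ at $p$-subgroups and $0$ at all other subgroups. It has the form $\sum_Pe_P[G/P]$. The element $e$ restricts to $1$ on a Sylow $p$-subgroup, and this restriction is injective on $\pi_0\mS_{T(2)}^{hG}$. So $e$ maps to $1$ in that ring, and applying $\int_{BG}$ gives the first formula. For the second one, sum the identity $1=\sum_Pe_P|(G/P)^{\rho(\Gamma_k)}|$ over all $\rho\colon\Gamma_k\to G$.
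\end{proof}

\section{Cardinalities in algebraic \texorpdfstring{$K$}{K}-theory}\label{sec:K}

The purpose of this section is to represent cardinalities of $p$-groups by modules over the connective Adams summand with a semilinear automorphism.

Let $L=KU_p^{h\mu_{p-1}}$ and $\ell=\tau_{\geq0}L$. These are $\mathbb E_\infty$-rings with $\pi_*\ell=\mZ_p[v_1]$ and $L=\ell[v_1^{-1}]$. The group $\mZ$ acts on both through $\psi=\psi^{1+p}$. We consider the symmetric monoidal stable $\infty$-categories
\[ \Cc^+=\Perf(\ell)^{h\mZ}\qquad\text{and}\qquad\Cc=\Perf(L)^{h\mZ}. \]
Their objects are perfect modules with a $\psi$-semilinear automorphism. We need two theorems about algebraic $K$-theory.
\begin{enumerate}[(K1)]
\item If a map of ring spectra is a $T(1)$-equivalence and a $T(2)$-equivalence, then it induces a $T(2)$-equivalence on $K$-theory \cite[Purity Theorem]{LMMT}.
\item If a finite $p$-group $P$ acts on an $L_1^f$-local idempotent complete stable $\infty$-category $\mathcal D$, then $L_{T(2)}K(\mathcal D^{hP})\to(L_{T(2)}K(\mathcal D))^{hP}$ is an equivalence \cite{CMNN}.
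\end{enumerate}

\begin{prop}\label{prop:purity}
Base change induces a $T(2)$-equivalence $K(\Cc^+)\to K(\Cc)$.
\end{prop}
\begin{proof}
For $Y$ in $\Cc$, the homotopy of $\tau_{\geq0}Y$ is finitely generated over the regular ring $\pi_*\ell$. So $\tau_{\geq0}Y$ is an object of $\Cc^+$, and its base change is $Y$. Hence base change is essentially surjective.

The fiber of $\ell\to L$ is bounded above. So for every $N$ in $\Cc^+$, the map from the endomorphism ring of $N$ to that of $L\otimes_\ell N$ has a bounded above fiber. Such spectra are $T(1)$-acyclic and $T(2)$-acyclic. By (K1), base change induces a $T(2)$-equivalence on the $K$-theory of the thick subcategories generated by these two objects. The claim follows by passing to the filtered colimit of these subcategories.
\end{proof}

We set $\Kc=L_{T(2)}K(\Cc)$, a $T(2)$-local $\mathbb E_\infty$-ring. The next result is a form of the main observation of \cite{BCSY}. We include the short proof.

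\begin{prop}\label{prop:card}
For every finite $p$-group $P$, the unit $\pi_0\mS_{T(2)}\to\pi_0\Kc$ takes $|BP|$ to the class of $L^{BP}$, with its Adams operation.
\end{prop}
\begin{proof}
Let $Y$ be a perfect $L$-module with an action of $P$. Tate vanishing shows that the $K(1)$-local homotopy orbits of $Y$ are dualizable as a $K(1)$-local $L$-module, with dual the homotopy fixed points of the dual of $Y$. A dualizable $K(1)$-local $L$-module has finite homotopy groups modulo $p$, so it is perfect. Therefore the diagonal $\Delta\colon\Cc\to\Fun(BP,\Cc)$ has a left adjoint $\Pi$, and $\Pi\Delta L\simeq L^{BP}$.

Induction from the trivial subgroup and restriction to it give maps
\[ K(\Cc)_{hP}\ \longrightarrow\ K(\Fun(BP,\Cc))\ \longrightarrow\ K(\Cc)^{hP}. \]
Their composite is the norm. The first map followed by $K(\Pi)$ is the fold map. By (K2) and Tate vanishing, we obtain equivalences
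\[ L_{T(2)}(\Kc_{hP})\ \simeq\ L_{T(2)}K(\Fun(BP,\Cc))\ \simeq\ \Kc^{hP}. \]
They identify $\int_{BP}$ with the map induced by $\Pi$, and $1\in\pi_0\Kc^{hP}$ with $[\Delta L]$.
\end{proof}

\section{\texorpdfstring{$\TR$}{TR} twisted by an Adams operation}\label{sec:TR}

In this section we recall $\TR$ with coefficients and prove the vanishing result, Proposition \ref{prop:bounded}. The general method is to take facts about $\THH(\ell)$ from Ausoni and Rognes and to show that twisting does not affect them.

\begin{construction}[$\TR$ with coefficients]\label{con:TR}
Let $R$ be a connective $\mathbb E_\infty$-ring with an automorphism $\sigma$. Let $R_\sigma$ be the bimodule obtained by twisting one action by $\sigma$, and set
\[ X_k\ =\ \THH(R;R_\sigma^{\otimes_Rp^k})\ =\ \THH(R;R_{\sigma^{p^k}}). \]
We use the following standard structure, which is natural in $(R,\sigma)$; see \cite{LM,KMN,DKNP} and \cite[Chapters II--IV]{NS}.
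\begin{enumerate}[(a)]
\item $X_k$ is a connective $\mathbb E_\infty$-ring with an action of $C_{p^k}$. It is the colimit, in $\mathbb E_\infty$-rings, of $R$ over the $p^k$-fold cover of $B\mZ$. In particular there is a ring map $\iota\colon R\to X_k$ that is equivariant for the projection $\mZ\to C_{p^k}$. For trivial $\sigma$ we get $\THH(R)$ with the restricted circle action.

\item There is a $C_{p^k}$-equivariant $\mathbb E_\infty$-map $\varphi\colon X_k\to X_{k+1}^{tC_p}$. Its underlying map is the value at $N=R_{\sigma^{p^k}}$ of a natural transformation
\[ \varphi_N\colon\THH(R;N)\ \longrightarrow\ \THH(R;N^{\otimes_Rp})^{tC_p} \]
between exact functors of the bimodule $N$.

\item The spectrum $\TR(R,\sigma)$ is the fiber of
\[ \varphi-\can\ \colon\ \prod_{k\geq0}X_k^{hC_{p^k}}\ \longrightarrow\ \prod_{k\geq0}X_{k+1}^{tC_{p^{k+1}}}, \]
where the target is identified with $\prod_k(X_{k+1}^{tC_p})^{hC_{p^k}}$. For a homotopy class $x$ we write $x^{(k)}$ for its image in $X_k^{hC_{p^k}}$. There is a map $\bF\colon\TR(R,\sigma)\to\TR(R,\sigma^p)$ such that $(\bF x)^{(0)}$ is the underlying class of $x^{(1)}$.

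\item $\TR(R,\sigma)$ has a complete descending filtration by the connective spectra $\Fil^k\simeq\TR(R,\sigma^{p^k})_{hC_{p^k}}$, with $\Fil^k/\Fil^{k+1}=(X_k)_{hC_{p^k}}$. The connecting map
\[ \delta_k\colon(X_k)_{hC_{p^k}}\ \longrightarrow\ \Sigma(X_{k+1})_{hC_{p^{k+1}}} \]
is induced by $\varphi$ and the boundary map $X_{k+1}^{tC_p}\to\Sigma(X_{k+1})_{hC_p}$. We write $\bV^k\colon\TR(R,\sigma^{p^k})\to\Fil^k$ for the canonical map. The image of $\bV^kx$ in $(X_k)_{hC_{p^k}}$ is the image of $x^{(0)}$.

\item There is a trace map $\trc\colon K(\Perf(R)^{h\mZ})\to\TR(R,\sigma)$, see \cite{LM,CLMPZ}. For $R=\mZ_p$ with trivial action, $\pi_0\TR$ is the ring $W=W(\mZ_p)$, with its usual operators $\bF$ and $\bV$ \cite{HM}. The trace of $(N,f)$ is then the Witt vector whose $k$-th ghost component is the Lefschetz number of $f^{p^k}$.
\end{enumerate}
\end{construction}

From now on $R=\ell$ and $\sigma$ is a power of $\psi$. We allow $\sigma$ to be the identity, and call this the \emph{untwisted case}. The maps $\ell\to\mZ_p\to\mF_p$ are equivariant for the trivial actions on $\mZ_p$ and $\mF_p$. So for every $\sigma$ there are maps
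\[ X_k\ \longrightarrow\ \THH(\mZ_p)\ \longrightarrow\ \THH(\mF_p) \]
that respect all of the structure above. The first map has $1$-connective fiber, so by (d) we have $\pi_0\TR(\ell,\sigma)=W$ and $V(1)_0\TR(\ell,\sigma)=W/p$. The trace of an object $N$ can be computed from $\mZ_p\otimes_\ell N$.

Here are the facts we need in the untwisted case, from \cite{MS} and \cite[Sections 2, 4--6]{AR}. The class $t$ is the generator of $H^2(BS^1)$, and all identities hold up to units.
\begin{enumerate}[(U1)]
\item $V(1)_*\THH(\ell)=E(\lambda_1,\lambda_2)\otimes\mF_p[\mu]$, with generators in degrees $2p-1$, $2q-1$ and $2q$. The class $\lambda_1$ has non-zero image in $V(1)_*\THH(\mZ_p)$.
\item On $V(1)$-homotopy, $\varphi\colon\THH(\ell)\to\THH(\ell)^{tC_p}$ is the localization away from $\mu$. The class $\varphi(\mu)$ is represented by $t^{-q}$ in the Tate spectral sequence.
\item The class $v$ is represented by $t\mu$ in the homotopy fixed point spectral sequence for $V(1)_*\THH(\ell)^{hS^1}$.
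\item In the Tate spectral sequence for $V(1)_*\THH(\ell)^{tS^1}$ there is a differential $d^{2p}(t)=t^{p+1}\lambda_1$.
\end{enumerate}
By (U2), the class $\mu$ has non-zero image in $\pi_{2q}\mF_p^{tC_p}$. The map to this group factors through $V(1)_{2q}\THH(\mF_p)$, so the image of $\mu$ there is non-zero as well. We write
\[ D\ =\ |\lambda_1\lambda_2|\ =\ 2q+2p-2 . \]

\begin{lemma}\label{lem:segal}
For all $\sigma$ and $k$, the ring $V(1)_*X_k$ is isomorphic to $E(\lambda_1,\lambda_2)\otimes\mF_p[\mu]$. The map $V(1)\otimes\varphi\colon V(1)\otimes X_k\to V(1)\otimes X_{k+1}^{tC_p}$ is equivalent, as a map of spectra, to the untwisted one.
\end{lemma}
\begin{proof}
Since $V(1)\otimes\ell\simeq\mF_p$, there are equivalences of ring spectra
\[ V(1)\otimes X_k\ \simeq\ \mF_p\otimes_\ell X_k\ \simeq\ \ell\otimes_{\ell\otimes\ell}\mF_p . \]
The last term does not depend on $\sigma$. By exactness in \ref{con:TR}(b), the map $V(1)\otimes\varphi_N$ is equivalent to $\varphi_{V(1)\otimes N}$. For $N=\ell_{\sigma^{p^k}}$, the bimodule $V(1)\otimes N$ is the discrete bimodule $\mF_p$, which again does not depend on $\sigma$.
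\end{proof}

\begin{lemma}\label{lem:Q}
Let $k\geq1$, and write $\bar X=V(1)\otimes X_k$. There is a $C_{p^k}$-equivariant map $V(2)\otimes X_k\to Q$ with the following properties.
\begin{enumerate}[\em (i)]
\item The homotopy of $Q$ is $\mF_p$ in degrees $0$, $2p-1$, $2q-1$ and $D$, and zero otherwise.
\item The map induces an equivalence on $C_{p^k}$-Tate constructions.
\item There is an equivariant pairing $\bar X\otimes Q\to Q$ whose restriction along $\bar X\to Q$ is the multiplication of $\bar X$ followed by $\bar X\to Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C=C_{p^k}$ act on $\mC$ by rotation, and consider the cofiber sequence $S(\mC)_+\to S^0\xrightarrow{a}S^\mC$. The spectrum of equivariant maps from $S(\mC)_+$ to $\bar X$ is $\bar X^{h\mZ}$. By \ref{con:TR}(a), the unit $V(1)\to\bar X^{h\mZ}$ factors through $(V(1)\otimes\ell)^{h\mZ}$, whose homotopy lies in degrees $-1$ and $0$. So $v$ has a null-homotopy there, unique up to homotopy. It determines an equivariant map
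\[ \tilde\mu\colon S^{2q-2}\otimes S^\mC\ \longrightarrow\ \bar X\qquad\text{with}\qquad\tilde\mu\circ a\simeq v . \]

We claim that the underlying class of $\tilde\mu$ in $\pi_{2q}\bar X$ is non-zero. The homotopy of $(V(1)\otimes\mF_p)^{h\mZ}$ vanishes above degree $2p$, so the null-homotopy of $v$ is unique in that spectrum too. Hence the image of $\tilde\mu$ in $V(1)\otimes\THH(\mF_p)$ does not depend on $\sigma$. In the untwisted case the underlying class of $\tilde\mu$ is $\mu$ by (U3), and we saw that $\mu$ has non-zero image in $V(1)_*\THH(\mF_p)$. This proves the claim.

Let $Q$ be the cofiber of right multiplication by $\tilde\mu$ on $\bar X$. Then (i) follows from Lemma \ref{lem:segal}, and (iii) follows from homotopy associativity. The factorization $v\simeq\tilde\mu\circ a$ gives a cofiber sequence
\[ \bar X\otimes\Sigma^{2q-1}S(\mC)_+\ \longrightarrow\ V(2)\otimes X_k\ \longrightarrow\ Q . \]
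Since $S(\mC)$ is a finite free $C$-complex, the first term has trivial Tate construction. This proves (ii).
\end{proof}

\begin{prop}\label{prop:bounded}
The group $V(2)_j\TR(\ell,\sigma)$ is zero for $j>D$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:segal} and (U2), the map $V(1)_*\varphi$ is injective. Its cokernel vanishes above degree $|\lambda_1\lambda_2\mu^{-1}|=2p-2$. So the homotopy of the fiber of $V(2)\otimes\varphi$ vanishes above degree $(2p-3)+(2q-1)=D-2$. Taking homotopy fixed points preserves this bound. Hence the map $\varphi$ in \ref{con:TR}(c) is bijective on $V(2)_j$ for $j\geq D$.

By Lemma \ref{lem:Q}(ii), the canonical map from $V(2)\otimes X_k^{hC_{p^k}}$ to $V(2)\otimes X_k^{tC_{p^k}}$ factors through $Q^{hC_{p^k}}$. The homotopy of that spectrum vanishes above degree $D$. So $\varphi-\can$ is bijective on $V(2)_j$ for all $j>D$.
\end{proof}

\section{The \texorpdfstring{$v_2$}{v2}-torsion in degree zero}\label{sec:torsion}

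The goal of this section is Theorem B. By Proposition \ref{prop:bounded}, the main task is to understand $V(2)_{2q-1}\TR(\ell,\psi)$. We show that each layer of the filtration contributes at most the class $\lambda_2$. We then lift all of these classes, starting from one that is supplied by $K$-theory.

\begin{construction}
Truncation is an equivariant map $V(2)\otimes X_k\to\mF_p$. It induces the \emph{edge map}
\[ V(2)_j(X_k)_{hC_{p^k}}\ \longrightarrow\ H_j(C_{p^k};\mF_p). \]
Composing $\delta_k$ with the edge map of the next layer, we obtain
\[ \theta_k\colon V(2)_j(X_k)_{hC_{p^k}}\ \longrightarrow\ H_{j-1}(C_{p^{k+1}};\mF_p). \]
By naturality, $\theta_k$ factors through $V(2)_j\THH(\mF_p)_{hC_{p^k}}$.

The groups $V(1)_*\ell_{h\mZ}$ are concentrated in degrees $0$ and $1$. They are spanned by the images $b_0$ and $b_1$ of the two cells of $\mS_{h\mZ}=\Sigma^\infty_+S^1$. By \eqref{eq:les}, there are unique classes
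\[ \xi_i\in V(2)_{2q-1+i}\,\ell_{h\mZ}\qquad\text{with}\qquad\partial\xi_i=b_i\qquad(i=0,1). \]
We use the same names for their images in $V(2)_*(X_k)_{hC_{p^k}}$ under $\iota$. The class $\xi_0$ comes from $V(2)_{2q-1}\ell$, so it is already defined in $V(2)_{2q-1}X_k$. By Lemma \ref{lem:segal} and \eqref{eq:les}, that group has basis $\xi_0,\lambda_2$.
\end{construction}

\begin{lemma}\label{lem:theta}
For all $\sigma$ and all $k\geq0$ we have $\theta_k(\xi_0)\neq0$, $\theta_k(\xi_1)\neq0$ and $\theta_k(\lambda_2)=0$.
\end{lemma}
\begin{proof}
The groups $V(1)_j(\mF_p)_{h\mZ}$ vanish for $j>2p+1$. So the image of $\xi_i$ in $V(2)_*(\mF_p)_{h\mZ}$ is determined by its boundary, and it does not depend on $\sigma$. For the first two claims we may therefore assume that we are in the untwisted case.

There, the circle $S^1/C_{p^k}$ acts on $\THH(\ell)_{hC_{p^k}}$, and $\delta_k$ is equivariant. Writing $d$ for the degree one operator of the circle action, we have $\xi_1=\pm d\xi_0$, and hence $\theta_k(\xi_1)=\pm d\,\theta_k(\xi_0)$. For $k=0$, fact (U3) says that $d\xi_0$ is the reduction of $\mu$, up to a unit. By (U2) we have $\theta_0(\mu)\neq0$. So $\theta_0(\xi_1)$ and $\theta_0(\xi_0)$ are non-zero.

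For general $k$, the class $\theta_k(\xi_0)$ is the image of $\theta_0(\xi_0)$ under the isomorphism $H_{2q-2}(C_p;\mF_p)\to H_{2q-2}(C_{p^{k+1}};\mF_p)$. By the Gysin sequence of $BC_{p^{k+1}}\to BS^1$, the operator $d$ is an isomorphism from $H_{2q-2}(C_{p^{k+1}};\mF_p)$ to $H_{2q-1}(C_{p^{k+1}};\mF_p)$. This proves the first two claims.

For the last claim we show that $\lambda_2$ maps to zero in $V(1)_*\THH(\mF_p)$, for every $\sigma$. For an $\ell$-module $Y$, the groups $V(1)_*Y=\pi_*(\mF_p\otimes_\ell Y)$ carry natural Bocksteins $Q_0$ and $Q_1$, associated to $p$ and $v_1$. They have degrees $-1$ and $1-2p$. Both annihilate $\lambda_2$, because $V(1)_*X_k$ vanishes in degrees $2q-2$ and $2q-2p$. On the other hand,
\[ V(1)_*\THH(\mF_p)\ =\ E(e_0,e_1)\otimes\pi_*\THH(\mF_p),\qquad Q_i=\partial/\partial e_i . \]
The common kernel of $Q_0$ and $Q_1$ is $\pi_*\THH(\mF_p)$, which is even by B\"okstedt's theorem. Since $\lambda_2$ has odd degree, its image is zero.
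\end{proof}

\begin{lemma}\label{lem:edge}
Let $k\geq1$. The kernel of the edge map on $V(2)_{2q-1}(X_k)_{hC_{p^k}}$ is spanned by $\xi_0$ and $\lambda_2$.
\end{lemma}
\begin{proof}
Consider the homotopy orbit spectral sequence $E^2_{s,t}=H_s(C_{p^k};V(2)_tX_k)$. In total degree $2q-1$, only the rows $t=0$, $2p-1$ and $2q-1$ contribute. The first is seen by the edge map, and the last gives the image of $V(2)_{2q-1}X_k$. The middle group $E^2_{2q-2p,2p-1}$ is one-dimensional. So it suffices to show that the differential
\begin{equation}\label{eq:d2p}
 d^{2p}\colon E^{2p}_{2q,0}\ \longrightarrow\ E^{2p}_{2q-2p,2p-1}
\end{equation}
is non-zero.

In the untwisted case this follows from (U4). Indeed, the generator of $H_{2m}(BS^1)$ corresponds to $t^{-m-1}$, and $d^{2p}(t^{-q-1})$ is a unit multiple of $t^{-q-1+p}\lambda_1$. Moreover, $BC_{p^k}\to BS^1$ is an isomorphism on mod $p$ homology in even degrees.

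Now consider the corresponding spectral sequence for $\THH(\mZ_p)$. It has nothing strictly between the rows $0$ and $2p-1$, so no earlier differential hits the row $2p-1$. By (U1) and the untwisted case, its differential \eqref{eq:d2p} is non-zero. Finally, $X_k\to\THH(\mZ_p)$ is an isomorphism on the row $0$ for every $\sigma$. So \eqref{eq:d2p} is non-zero for $X_k$ as well.
\end{proof}

\begin{lemma}\label{lem:leading}
Suppose that $x\in V(2)_{2q-1}\TR(\ell,\sigma)$ lifts to $\Fil^k$, where $k\geq0$. Then $x$ has a lift whose image in $(X_k)_{hC_{p^k}}$ is a multiple of $\lambda_2$.
\end{lemma}
\begin{proof}
If $k\geq1$, we may change a lift by the image of any multiple of $\xi_1$ under the boundary map
\[ V(2)_{2q}(X_{k-1})_{hC_{p^{k-1}}}\ \longrightarrow\ V(2)_{2q-1}\Fil^k . \]
The group $H_{2q-1}(C_{p^k};\mF_p)$ is one-dimensional, and $\theta_{k-1}(\xi_1)\neq0$. So we can arrange that the image $\bar x$ of the lift in $(X_k)_{hC_{p^k}}$ is in the kernel of the edge map. By Lemma \ref{lem:edge}, we then have $\bar x=a\xi_0+a'\lambda_2$ for some $a,a'\in\mF_p$. For $k=0$ this holds automatically.

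Since $\bar x$ comes from $\Fil^k$, it is annihilated by $\delta_k$, and hence by $\theta_k$. Lemma \ref{lem:theta} gives $a=0$.
\end{proof}

In particular, $x^{(0)}$ is always a multiple of $\lambda_2$. The next lemma shows that the non-vanishing of this multiple is preserved by $\bF$.

\begin{lemma}\label{lem:propagate}
Let $x\in V(2)_{2q-1}\TR(\ell,\sigma)$. If $x^{(0)}\neq0$, then $(\bF x)^{(0)}\neq0$.
\end{lemma}
\begin{proof}
We may assume that $x^{(0)}=\lambda_2$, so that $\varphi(\lambda_2)=\can(x^{(1)})$. Suppose that the underlying class of $x^{(1)}$ is zero. We use the spectrum $Q$ of Lemma \ref{lem:Q} for $k=1$, and write $\bar X=V(1)\otimes X_1$.

The homotopy of $\tau_{<D}Q$ vanishes above degree $2q-1$. So the image of $x^{(1)}$ in $\pi_{2q-1}(\tau_{<D}Q)^{hC_p}$ is detected by its underlying class, and is therefore zero. It follows that the image of $\varphi(\lambda_2)$ in $Q^{tC_p}$ lifts to
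\[ \pi_{2q-1}(\tau_{\geq D}Q)^{tC_p}\ =\ \hat H^{2p-1}(C_p;\mF_p). \]

We multiply this class by $\varphi(\lambda_1)$. Since $\tau_{\geq D}Q=\Sigma^D\mF_p$, the restricted pairing $\bar X\otimes\tau_{\geq D}Q\to Q$ factors through a multiple of the standard pairing $\mF_p\otimes\Sigma^D\mF_p\to\Sigma^D\mF_p$. The class $\varphi(\lambda_1)$ also has odd degree, and the product of two odd classes in $\hat H^*(C_p;\mF_p)$ is zero. Hence $\varphi(\lambda_1\lambda_2)$ maps to zero in $\pi_DQ^{tC_p}=V(2)_DX_1^{tC_p}$.

By \eqref{eq:les}, the class $\varphi(\lambda_1\lambda_2)$ then lies in $v\cdot V(1)_{2p}X_1^{tC_p}$. By Lemma \ref{lem:segal} and (U2), the groups $V(1)_jX_1^{tC_p}$ vanish unless $j$ is congruent to $0$, $2p-2$, $2p-1$ or $-1$ modulo $2q$. So $\varphi(\lambda_1\lambda_2)=0$, which contradicts the injectivity of $V(1)_*\varphi$.
\end{proof}

We now specialize to $\sigma=\psi$. We set $\epsilon_i=\bV^i(1)\in W$. The $k$-th ghost component of $\epsilon_i$ is $0$ for $k<i$ and $p^i$ for $k\geq i$. Every Witt vector is uniquely an infinite sum $\sum_ic_i\epsilon_i$ with $c_i\in\mZ_p$.

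The $\ell$-module $\mZ_p=\ell/v_1$ is an object of $\Cc^+$. The operation $\psi$ acts on $\pi_*(\mZ_p\otimes_\ell\mZ_p)$ by $1$ in degree $0$ and by $a=(1+p)^{p-1}$ in degree $2p-1$. So the trace of this object is
\[ w\ =\ 1-[a]\ =\ (1-a)\,\epsilon_0+\sum_{i\geq1}\frac{a^{p^{i-1}}-a^{p^i}}{p^i}\,\epsilon_i , \]
where $[a]$ is the multiplicative representative. Since $a-1$ has $p$-adic valuation one, the coefficient of $\epsilon_0$ is divisible by $p$, and all other coefficients are units. In particular, $w$ lies in the image of $\bV$ on $W/p$. The identities $\bF\bV=p$ and $\bV x\cdot\bV y=p\bV(xy)$ then show that in $W/p$,
\begin{equation}\label{eq:w}
 \bF w=0\qquad\text{and}\qquad(W/p)\cdot w=\mF_p\cdot w .
\end{equation}

\begin{theorem}\label{thm:kernel}
The kernel of $W/p=V(1)_0\TR(\ell,\psi)\to T(2)_0\TR(\ell,\psi)$ is $\mF_p\cdot w$. In particular, the images of $\epsilon_0,\epsilon_1,\epsilon_2,\dots$ are linearly independent.
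\end{theorem}
\begin{proof}
We write $Z=\TR(\ell,\psi)$. The kernel consists of the classes that are annihilated by a power of $v$. Suppose that $y\in V(1)_0Z$ satisfies $v^my=0$ with $m\geq2$. Then $v^{m-1}y$ is the boundary of a class in $V(2)_{m(2q-2)+1}Z$. This group is zero by Proposition \ref{prop:bounded}, because $4q-3>D$. By induction, the kernel is annihilated by $v$ itself. So it is the image of
\[ \partial\colon V(2)_{2q-1}Z\ \longrightarrow\ W/p . \]

Since $L\otimes_\ell\mZ_p=0$, Proposition \ref{prop:purity} shows that $[\mZ_p]$ maps to zero in $T(2)_0K(\Cc^+)$. Hence $w$ lies in the kernel, and we can choose $x\in V(2)_{2q-1}Z$ with $\partial x=w$.

We claim that $x^{(0)}\neq0$. Otherwise $x$ lifts to $\Fil^1$. By Lemma \ref{lem:leading}, there is a lift whose image in $(X_1)_{hC_p}$ is a multiple of $\lambda_2$. Because $\partial\lambda_2=0$, the class $w$ then lifts to $\Fil^2$. This is impossible, since the coefficient of $\epsilon_1$ in $w$ is a unit.

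By Lemmas \ref{lem:leading} and \ref{lem:propagate}, the class $(\bF^kx)^{(0)}$ is a non-zero multiple of $\lambda_2$ for every $k\geq0$. So the image of $x_k=\bV^k\bF^kx\in V(2)_{2q-1}\Fil^k$ in $(X_k)_{hC_{p^k}}$ is a unit times the image of $\lambda_2$. By \eqref{eq:w}, we have $\partial x_k=\bV^k\bF^kw=0$ for $k\geq1$.

Finally, let $z\in V(2)_{2q-1}Z$ be arbitrary. By Lemma \ref{lem:leading} and induction on $k$, the class $z$ is a linear combination of $x_0,\dots,x_{k-1}$ and a class that lifts to $\Fil^k$. Therefore $\partial z$ lies in $\mF_p\cdot w+\bV^k(W/p)$ for every $k$. The intersection of these subspaces is $\mF_p\cdot w$. No non-zero multiple of $w$ is a finite sum of the $\epsilon_i$, so the last statement follows.
\end{proof}

\section{The character formula}\label{sec:formula}

We now combine the previous sections to prove Theorem A.

\begin{construction}
We set $U=T(2)_0\TR(\ell,\psi)$, and we let $\tau$ be the composite
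\[ \pi_0\mS_{T(2)}\longrightarrow\pi_0T(2)\longrightarrow T(2)_0K(\Cc)\ \cong\ T(2)_0K(\Cc^+)\xrightarrow{\ \trc\ }U . \]
The second map is the unit, and the isomorphism is Proposition \ref{prop:purity}. We continue to write $\epsilon_i$ for the image of $\epsilon_i$ in $U$. Then $\tau(1)=\epsilon_0$, and so $\tau(\mZ_p)=\mF_p\cdot\epsilon_0$.

Let $(a_k)_{k\geq0}$ be an eventually constant sequence in $\mZ_{(p)}$ with $a_k\equiv a_{k-1}$ modulo $p^k$ for all $k\geq1$. We call such a sequence \emph{admissible}, and we write
\[ \td{a_k}\ =\ a_0\,\epsilon_0+\sum_{i\geq1}\frac{a_i-a_{i-1}}{p^i}\,\epsilon_i . \]
As an element of $W$, this is the Witt vector with ghost components $a_k$.
\end{construction}

\begin{theorem}\label{thm:formula}\
\begin{enumerate}[\em (i)]
\item For every finite group $G$, the sequence $|\Hom(\Gamma_k,G)|/|G|$ is admissible, and
\[ \tau\big(|BG|\big)\ =\ \big\langle\,|\Hom(\Gamma_k,G)|/|G|\,\big\rangle . \]
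\item For every compact orbispace $X$, the sequence $\chi_k(X)$ is admissible, and
\[ \tau\big(\chi_{T(2)}(X(1))\big)\ =\ \big\langle\chi_k(X)\big\rangle . \]
\end{enumerate}
\end{theorem}
\begin{proof}
(i) By Lemma \ref{lem:sylow}, we may assume that $G=P$ is a $p$-group. By the Atiyah--Segal theorem, $KU_p^{BP}$ is even, and its $\pi_{2j}$ is $R\cdot\beta^j$. Here $R=R(P)\otimes\mZ_p$ is the $p$-adic representation ring and $\beta$ is the Bott class. Decompose $R=\bigoplus_{j=0}^{p-2}R_j$, where $\zeta\in\mu_{p-1}$ acts on $R_j$ by $\zeta^{-j}$. Then $\pi_{2j}L^{BP}=R_j\cdot\beta^j$ for $0\leq j\leq p-2$.

The object $N=\tau_{\geq0}L^{BP}$ of $\Cc^+$ has base change $L^{BP}$. So by Proposition \ref{prop:card}, the element $\tau(|BP|)$ is the image of $\trc[N]\in W$. We have
\[ \pi_*(\mZ_p\otimes_\ell N)\ =\ \bigoplus_{j=0}^{p-2}R_j\cdot\beta^j,\qquad\text{and hence}\qquad\trc[N]\ =\ \sum_{j=0}^{p-2}[1+p]^j\cdot r_j , \]
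where $r_j\in W$ is the trace of $(R_j,\psi)$.

The element $\sum_{j=0}^{p-2}[1+p]^j$ is a unit of the local ring $W$. So $1-[1+p]$ is a multiple of $w=1-[1+p]^{p-1}$. By \eqref{eq:w} and Theorem \ref{thm:kernel}, every multiple of $w$ maps to zero in $U$. Hence $\tau(|BP|)$ is the image of $\sum_jr_j$.

The $k$-th ghost component of $\sum_jr_j$ is the trace of $\psi^{u_k}$ on the representation ring. We compute this trace on class functions. It is the number of conjugacy classes of $P$ that are fixed by $g\mapsto g^{u_k}$, which equals
\[ \sum_{g\,\sim\,g^{u_k}}\frac{|C\td{g}|}{|P|}\ =\ \frac{|\{(g,y)\in P\times P:ygy^{-1}=g^{u_k}\}|}{|P|}\ =\ \frac{|\Hom(\Gamma_k,P)|}{|P|}. \]
The sum on the left is over elements of $P$. This sequence is eventually constant, and it is admissible because it consists of the ghost components of a Witt vector.

(ii) By additivity, we may assume that $X=B_{\gl}G$ with $G$ finite. Burnside's lemma gives
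\[ \chi_k(G)\ =\ |G\bs\Hom(\Gamma_k,G)|\ =\ \sum_{[h]\in G\bs G}\frac{|\Hom(\Gamma_k,C\td{h})|}{|C\td{h}|}. \]
So the claim follows from \eqref{eq:dim} and part (i).
\end{proof}

Theorem A is part (ii) for $X=B_{\gl}G$, together with the linear independence in Theorem \ref{thm:kernel}. The coefficients are integers because the $\chi_k(G)$ form an admissible sequence of integers.

\begin{remark}\label{rk:cycles}
Let $G$ be finite, and let $\gamma$ be the permutation $[g,h]\mapsto[g^{1+p},h]$ of $G\bs G_{2,p}$. We claim that $\chi_k(G)$ is the number of fixed points of $\gamma^{p^k}$. Both numbers are $1/|G|$ times a count of triples $(g,y,h)$ in which $g$ has $p$-power order, $ygy^{-1}=g^{u_k}$, and $h$ commutes with $g$ and $y$. For the first count $y$ must have $p$-power order, and for the second count $h$ must. Moving the prime-to-$p$ part of $h$ to $y$ is a bijection between the two sets of triples. It follows that the coefficient of $\epsilon_i$ in Theorem A is the number of cycles of $\gamma$ of length $p^i$.
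\end{remark}

\section{Computations and examples}\label{sec:examples}

In this section we evaluate the formula and prove Theorem C.

\begin{eg}[Cyclic groups]\label{eg:cyclic}
Let $j\geq1$. For $G=C_{p^j}$, the ratio $|\Hom(\Gamma_k,G)|/|G|$ is $p^{\min(k+1,j)}$. So Theorem \ref{thm:formula}(i) gives
\[ \tau\big(|BC_{p^j}|\big)\ =\ -(\epsilon_1+\dots+\epsilon_{j-1}). \]
Hence $1$ and the cardinalities $|BC_{p^j}|$ for $j\geq2$ are linearly independent in $\pi_0T(2)$. This is the statement that we attributed in the introduction to Burklund, Carmeli, Hahn, Levy, Schlank and Yanovski. By \eqref{eq:dim}, the Euler characteristic of $BC_{p^j}$ is $p^j|BC_{p^j}|$, and it maps to zero in $\pi_0T(2)$.
\end{eg}

To find Euler characteristics that survive modulo $p$, we determine the leading coefficient of the formula for a suitable class of groups.

\begin{prop}\label{prop:top}
Let $G$ be a discrete group with a finite model for $\un{E}G$. Suppose that the largest order of a $p$-element of $G$ is $p^j$, with $j\geq2$. Suppose also that every element $g$ of order $p^j$ has a finite centralizer with Sylow $p$-subgroup $\td{g}$. Let $n$ be the number of conjugacy classes of such elements. Then
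\[ \tau\big(\chi_{T(2)}(BG)\big)\ \equiv\ -n\cdot\epsilon_{j-1}\qquad\text{modulo the span of }\epsilon_0,\dots,\epsilon_{j-2}. \]
\end{prop}
\begin{proof}
For $k\geq j-1$, the set $\Hom(\Gamma_k,G)$ consists of the commuting pairs $(g,y)$ of $p$-elements. So the coefficient of $\epsilon_i$ vanishes for $i\geq j$. It remains to compare $\chi_{j-1}(G)$ with $\chi_{j-2}(G)$. We set $u=u_{j-2}$, which is congruent to $1+p^{j-1}$ modulo $p^j$.

Pairs $(g,y)$ in which $g$ has order less than $p^j$ contribute equally to both numbers. If $g$ has order $p^j$, then the centralizer of the pair is finite, so its conjugacy class contributes $1$. We fix such a $g$ and count the possible $y$ up to conjugation by $C\td{g}$. By Burnside's normal complement theorem, $C\td{g}=\td{g}\times C'$, where $C'$ has order prime to $p$.

For $\chi_{j-1}(G)$, the element $y$ is a $p$-element of $C\td{g}$. This gives $p^j$ classes.

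For $\chi_{j-2}(G)$, there is no possible $y$ unless $g$ is conjugate to $g^u$. Suppose that it is. The elements that conjugate $g$ to $g^u$ form a coset of $C\td{g}$, and they generate a finite group $E$ in which $C\td{g}$ has index $p$. The quotient $S=E/C'$ is a $p$-group. By Sylow's theorem, the $p$-elements of $E$ over a given element of $S$ form a single $C'$-conjugacy class. So we must count the orbits of $\td{g}$, acting by conjugation, on a coset of $\td{g}$ in $S$. On this coset, conjugation by $g$ is translation by an element of order $p$. This gives $p^{j-1}$ classes.

Let $n_0$ be the number of conjugacy classes of elements of order $p^j$ that are fixed by $g\mapsto g^u$. The $p$-th power of this permutation is the identity, so $n_0\equiv n$ modulo $p$. The coefficient of $\epsilon_{j-1}$ is
\[ \frac{p^jn-p^{j-1}n_0}{p^{j-1}}\ =\ pn-n_0\ \equiv\ -n\pmod p . \qedhere \]
\end{proof}

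\begin{eg}[Symmetric groups]\label{eg:symmetric}
The elements of order $p^j$ in $\Sigma_{p^j}$ are the $p^j$-cycles. They form one conjugacy class, and each generates its own centralizer. By Proposition \ref{prop:top}, the element
\[ \chi_{T(2)}(B\Sigma_{p^j})-\chi_{K(2)}(B\Sigma_{p^j}) \]
has image under $\tau$ with leading term $-\epsilon_{j-1}$, for every $j\geq2$. Since $\tau$ factors through $\pi_0T(2)$, these elements are linearly independent there. They map to zero in $\pi_0\mS_{K(2)}$ by Lemma \ref{lem:K2}. This proves the first statement of Theorem C. In particular, the kernel of $\pi_0\mS_{T(2)}\to\pi_0\mS_{K(2)}$ is not a finitely generated $\mZ_p$-module.

The integer $\chi_{K(2)}(B\Sigma_{p^2})$ is the number of isomorphism classes of $\mZ_p^2$-sets of cardinality $p^2$. There are $p^2+p+1$ transitive ones and $\binom{2p+1}{p}$ others. For $p=5$ the total is $493$.
\end{eg}

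\begin{eg}[Symplectic groups]\label{eg:symplectic}
Let $j\geq2$ and $G=Sp_{p^{j-1}(p-1)}(\mZ)$. As an arithmetic group, $G$ has a finite model for $\un{E}G$ \cite{Ji}. Let $F=\mQ(\zeta_{p^j})$, with maximal real subfield $F^+$. An element of order $p^j$ has the $p^j$-th cyclotomic polynomial as its characteristic polynomial, and there are no elements of order $p^{j+1}$. Such an element makes the symplectic lattice into a fractional ideal $I$ of $F$. Its centralizer is the group of units $x$ with $x\bar x=1$, which is cyclic of order $2p^j$. So Proposition \ref{prop:top} applies.

We recall the count of conjugacy classes, compare \cite{Brown}. The different of $F$ has a purely imaginary generator $\delta$. The invariant unimodular alternating forms on $I$ are the forms $\mathrm{Tr}(x\bar y/\delta a)$, where $a\in F^+$ satisfies $I\bar I=(a)$. The pairs $(I,a)$ up to scaling form a group. It is an extension of the kernel of the surjective norm $\Cl(F)\to\Cl(F^+)$ by the finite $2$-group of units of $F^+$ modulo norms of units of $F$. So the number $n$ in Proposition \ref{prop:top} is a power of $2$ times the relative class number $h^-(F)$.

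By theorems of Kummer and Iwasawa, $p$ divides $h^-(F)$ if and only if $p$ is irregular \cite[Chapters 5 and 10]{Washington}. For regular $p$, the argument of Example \ref{eg:symmetric} therefore applies to this sequence of symplectic groups. For $j=2$ and any $p\geq 5$, the coefficient of $\epsilon_1$ in $\tau(\chi_{T(2)}(BG))$ vanishes exactly when $p$ is irregular, and all higher coefficients are zero. This completes the proof of Theorem C.
\end{eg}

\end{document}
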